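# The fully nonlinear obstacle problem without a sign condition: global solutions and free boundary regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be convex and uniformly elliptic. We study $F(D^2u)=\chi_{\{\nabla u\ne0\}}$, which includes the no-sign obstacle problem. We prove that every global solution of quadratic growth is a quadratic polynomial or is convex. We deduce Caffarelli's regular/singular dichotomy in all dimensions, with no sign or thickness assumption. For convex operators, this solves a problem left open by Figalli and Shahgholian. If $F\in C^1$, we also prove that blow-ups at singular points are unique and that the singular set lies locally in $C^1$ manifolds.

## 1. Introduction

Let $n\ge2$. We call a function $F$ on symmetric matrices *admissible* if it is convex, $F(0)=0$, and
$$\lambda\operatorname{tr}N\le F(A+N)-F(A)\le\Lambda\operatorname{tr}N\qquad\text{for all }A\text{ and all }N\ge0,$$
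where $0<\lambda\le\Lambda$. Throughout, $F$ is admissible. A *solution* in an open set $U$ is a function $u\in W^{2,n}_{\rm loc}(U)$ with
$$F(D^2u)=\chi_{\{\nabla u\neq0\}}\quad\text{a.e. in }U.\tag{1.1}$$
Solutions are $C^{1,1}_{\rm loc}$ by [FS]. We write
$$\Omega=\{\nabla u\ne0\},\qquad Z=\{\nabla u=0\},\qquad \Gamma=\partial\Omega\cap U.$$
Let $K\subset Z$ be the support of the measure $\chi_Z\,dx$. Then $U\setminus K$ is the largest open set in which $F(D^2u)=1$.

Equation (1.1) is the superconductivity problem of [CS]. It includes the *no-sign obstacle problem*
$$F(D^2u)=\chi_{\mathcal O},\qquad u=|\nabla u|=0\ \text{ outside the open set }\mathcal O.$$
Indeed, $D^2u=0$ a.e. on $Z$, so $\mathcal O\cap Z$ is a null set. Hence (1.1) holds and $\partial\mathcal O\cap U\subset\Gamma$.

### 1.1. Previously known results

*The Laplacian.* For $u\ge0$ the theory is due to Caffarelli [C1, C2]. Without a sign condition, the classification of global solutions and the regularity of the free boundary are due to Caffarelli–Karp–Shahgholian [CKS] and Caffarelli–Salazar–Shahgholian [CSS]; see also [PSU]. These proofs use monotonicity formulas that are unavailable for nonlinear $F$. Uniqueness of singular blow-ups was proved by Chen–Feng–Li [CFL] for the no-sign problem, and by Chen–Feng–Li–Wang [CFLW] for (1.1).

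*Convex $F$ and $u\ge0$.* Regular points were treated by Lee [L]. For $F\in C^{1,\alpha}$, Savin and Yu [SY] proved uniqueness of singular blow-ups and a quantitative stratification. For recent work on nonnegative global solutions, see [CL].

*Convex $F$ and no sign condition.* After partial results in [LS], Figalli and Shahgholian [FS] proved the $C^{1,1}$ estimate. They classified global solutions, and proved that $\Gamma$ is $C^1$, under the assumption that the coincidence set is uniformly thick **at all scales and at all free boundary points** concerned. For (1.1), their regularity theorem also requires $F\in C^1$. Indrei and Minne [IM1] extended these results to more general operators, keeping the thickness assumption. As stated in [FS, §1.1], "a complete regularity of the free boundary still remains open due to lack of new technique to classify global solutions." To my knowledge, the thickness assumption has not been removed since.

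### 1.2. New results

**Theorem 1 (saddles are removable).** For every $\mu>0$ there is $\varepsilon=\varepsilon(n,\lambda,\Lambda,\mu)>0$ with the following property. Let $u$ be a solution in $B_1$, and let $p$ be a quadratic polynomial with
$$F(D^2p)=1,\qquad \lambda_{\min}(D^2p)\le-\mu,\qquad |u-p|\le\varepsilon\ \text{ in }B_1.$$
Then $F(D^2u)=1$ in $B_{1/2}$, that is, $K\cap B_{1/2}=\emptyset$.

**Theorem 2 (global solutions).** Let $u$ be a solution in $\mathbb R^n$ with $|u(x)|\le C(1+|x|^2)$.

1. If $|Z|=0$, then $u$ is a quadratic polynomial.
2. If $|Z|>0$, then $u$ is convex. Hence $Z$ is convex with nonempty interior, and $w=u-\min u\ge0$ solves $F(D^2w)=\chi_{\{w>0\}}$.

For $x\in\Gamma$ put $u_{x,r}(y)=r^{-2}(u(x+ry)-u(x))$ and $u_r=u_{0,r}$. A *blow-up* at $x$ is a $C^1_{\rm loc}$ limit of $u_{x,r_j}$ with $r_j\to0$. Set
$$\|w\|_*=\sup_{B_1}|\nabla w|,\qquad p_A(y)=\tfrac12Ay\cdot y,\qquad \mathcal Q=\{p_A:F(A)=1\}.$$
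We write $\operatorname{dist}_*$ for the distance given by $\|\cdot\|_*$. The *half-space solutions* are $h_e(y)=\frac12\gamma_e(y\cdot e)_+^2$, where $|e|=1$ and $\gamma_e\in[1/\Lambda,1/\lambda]$ satisfies $F(\gamma_e\,e\otimes e)=1$. The *width* of a set is the least distance between two parallel hyperplanes enclosing it.

**Theorem 3 (dichotomy).** Given $M$, there is a positive function $\sigma$ with $\sigma(0+)=0$, depending only on $n,F,M$, with the following property. If $u$ is a solution in $B_1$ with $|D^2u|\le M$ and $0\in\Gamma$, then exactly one of the following holds.

* **(R)** In some ball $B_{r_0}$, $\Gamma$ is a $C^1$ graph with $Z$ on one side and $\Omega$ on the other, and $w=u-u(0)$ is a nonnegative solution of $F(D^2w)=\chi_{\{w>0\}}$. Moreover, $u_r$ converges to a half-space solution as $r\to0$.
* **(S)** $\operatorname{dist}_*(u_r,\mathcal Q)\le\sigma(r)$ for all $r\in(0,1]$. If in addition $0\in K$, every blow-up $p_A$ at $0$ has $A\ge0$.

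If $Z\cap B_r$ has width at least $4n\Lambda\sigma(r)r$ for a **single** $r\le1/2$, then (R) holds, with $r_0$ depending only on $n,F,M,r$.

Let $\Sigma$ be the set of free boundary points of type (S).

**Theorem 4 (singular set).** Suppose also that $F\in C^1$. Then the blow-up at each $x\in\Sigma$ is a unique polynomial $p_{A(x)}\in\mathcal Q$, and $A$ is continuous on $\Sigma$. Near any $x_0\in\Sigma$, the set $\Sigma$ is contained in a $C^1$ manifold of dimension $\dim\ker A(x_0)\le n-1$.

Theorems 1–3 need no differentiability of $F$. In case (R) the problem becomes the classical one, so the known higher regularity results apply.

Two consequences appear to be new even in the previously studied settings.

* For the Laplacian, Theorem 1 shows that a sign-changing blow-up occurs only at a critical point of a smooth solution of $\Delta u=1$. So the restriction to nonnegative blow-ups in [JS] omits only such points.
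* For $u\ge0$, Theorem 4 lowers the assumption $F\in C^{1,\alpha}$ of [SY] to $F\in C^1$, although it does not give their rates.

Concave operators are not treated here.

### 1.3. Method

The strategy comes from Indrei and Minne's work [IM2] on a different question, the contact between the free boundary and a fixed boundary. They replace monotonicity formulas by two steps.

1. They blow up along a sequence that extremizes a scale-invariant quantity, namely $\partial_eu/x_n$. The maximum principle forces the limit to be a saddle-shaped polynomial, unless the extremal value is zero [IM2, Theorem 2.1].
2. They show that such a saddle keeps the interior of the coincidence set away from the point [IM2, Lemma 2.2]. Their proof of this step is two-dimensional.

Theorem 1 is an interior version of the second step in every dimension. Its proof is in the spirit of Savin's small perturbation theorem [S]. For the first step we extremize $\partial_{ee}u$, as in [FS, Proposition 3.2], where the resulting saddle was excluded by the thickness assumption. The ratio $\partial_eu/x_n$ itself is used in Lemma 7.

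For Theorem 4 we compare averaged Hessians with a positive definite matrix. For the Laplacian this idea appears in [M, CFL, CFLW]. The new point is that the errors caused by the nonlinearity can be summed.

## 2. Standard tools

Matrices carry the inner product $A:B=\operatorname{tr}AB$ and the associated norm. We write $A^\circ=A-\frac{\operatorname{tr}A}nI$, and $A=A^+-A^-$ for the decomposition into positive and negative parts. The Pucci operators are
$$\mathcal P^+(N)=\Lambda\operatorname{tr}N^+-\lambda\operatorname{tr}N^-,\qquad \mathcal P^-(N)=-\mathcal P^+(-N).$$
They satisfy $\mathcal P^-(N)\le F(A+N)-F(A)\le\mathcal P^+(N)$. We use the following known facts.

**(T1)** A solution in $B_1$ satisfies $\|D^2u\|_{L^\infty(B_{1/2})}\le C(n,\lambda,\Lambda,\|u\|_{L^\infty(B_1)})$. This is [FS, Theorem 1.2] together with the interior $W^{2,p}$ estimate [CC, Chapter 7].

**(T2)** We use the Krylov–Safonov Hölder estimate and the strong maximum principle for Pucci inequalities [CC, Chapter 4]. We also use Hopf's lemma in the following form, where $B_R^+=B_R\cap\{x_n>0\}$. Suppose $g\ge0$ and $\mathcal P^-(D^2g)\le0$ in $B_R^+$, and $g\ge c>0$ on a given ball in $B_R^+$. Then $g\ge c'x_n$ in $B_{R/2}^+$, with $c'>0$ independent of $g$.

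**(T3)** If $G$ is admissible and $G(D^2w)=0$ in $B_1$ in the viscosity sense, then $\|w\|_{C^{2,\alpha}(B_{1/2})}\le C\|w\|_{L^1(B_1)}$, where $\alpha$ and $C$ depend only on $n,\lambda,\Lambda$. This is the Evans–Krylov theorem combined with the local maximum principle [CC, Chapters 4 and 6]. It applies to $F(D^2v)=1$ after subtracting a polynomial in $\mathcal Q$. By scaling, an entire solution of $F(D^2v)=1$ with quadratic growth is a quadratic polynomial.

**(T4)** (Jensen's lemma [CIL, Lemma A.3].) If $w\in C^{1,1}$ has a local maximum, then $\{D^2w\le tI\}$ has positive measure for every $t>0$. In particular, elliptic inequalities that hold a.e. for a $C^{1,1}$ function hold in the viscosity sense.

**Lemma 5.**

(i) Let $F(D^2v)=1$ in an open set, let $e\in\mathbb R^n$, and put $c_0=2\lambda/(n\Lambda^2)$. Then, in the viscosity sense,
$$\mathcal P^-(D^2\partial_ev)\le0,\qquad \mathcal P^-(D^2\partial_{ee}v)\le0,\qquad \mathcal P^-\big(D^2(\partial_ev-|\nabla v|^2)\big)\le-c_0.$$

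(ii) If solutions $u_j$ with $|D^2u_j|\le M$ converge to $v$ in $C^1_{\rm loc}$, then $v$ is a solution. If $0\in\Gamma(u_j)$ for all $j$, then $0\in\Gamma(v)$.

*Proof.* (i) Suppose first that $F$, and hence $v$, is smooth. Let $L=DF(D^2v):D^2$. Differentiating the equation gives $L\partial_ev=0$ and, by convexity, $L\partial_{ee}v\le0$. Also $L|\nabla v|^2\ge2\lambda|D^2v|^2\ge c_0$, because $1\le\Lambda\sqrt n\,|D^2v|$.

In general, mollify $F$ and subtract a constant to obtain smooth admissible operators. Solve the corresponding Dirichlet problems in a small ball with boundary values $v$. By comparison and (T3), these solutions converge to $v$ in $C^2_{\rm loc}$. The viscosity inequalities pass to the limit.

(ii) Near a point where $\nabla v\ne0$, we have $F(D^2u_j)=1$ for large $j$, and this passes to the limit. On $Z(v)$ we have $D^2v=0$ a.e. So $v$ is a solution.

Next we recall nondegeneracy. Let $u$ be a solution, $x\in\Omega$, $\overline{B_r(x)}\subset U$ and $c=1/(4n\Lambda)$. Suppose $u-c|\cdot-x|^2$ has a local maximum at $y$. Then $\nabla u(y)=2c(y-x)$, which forces $y\ne x$ and $y\in\Omega$. This gives the contradiction $1=F(D^2u(y))\le2cn\Lambda=\frac12$. Hence
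$$\max_{\partial B_r(x)}u\ge u(x)+cr^2.$$
By continuity this also holds for $x\in\Gamma$. Passing to the limit, $v$ is not constant near $0$. Since $\nabla v(0)=0$, we get $0\in\Gamma(v)$. ∎

## 3. Proof of Theorem 1

The equation $F(D^2u)=1$ fails only where $D^2u=0$. A test function with a negative Hessian eigenvalue, touching $u$ from above, cannot detect that set. The next lemma makes use of this.

**Lemma 6.** There are $\rho\in(0,\frac12)$ and $C_0$, depending only on $n,\lambda,\Lambda$, and for each $\mu>0$ there is $\varepsilon_1(\mu)=\varepsilon_1(n,\lambda,\Lambda,\mu)>0$, such that the following holds. If $u,p$ satisfy the hypotheses of Theorem 1 with $0<\varepsilon\le\varepsilon_1(\mu)$, then some quadratic polynomial $p'$ satisfies
$$F(D^2p')=1,\qquad |D^2p'-D^2p|\le C_0\varepsilon,\qquad |u-p'|\le\tfrac12\varepsilon\rho^2\ \text{ in }B_\rho.$$

*Proof.* The constants $\rho$ and $C_0$ are fixed below. Suppose the lemma fails for a fixed $\mu$ along a sequence $F_j,u_j,p_j$ with $\varepsilon_j\to0$. Put
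$$A_j=D^2p_j,\qquad w_j=\frac{u_j-p_j}{\varepsilon_j},\qquad G_j(N)=\frac{F_j(A_j+\varepsilon_jN)-1}{\varepsilon_j}.$$
Each $G_j$ is admissible, and $|w_j|\le1$. At almost every point,
$$\text{either}\quad G_j(D^2w_j)=0\quad\text{or}\quad D^2w_j=-A_j/\varepsilon_j.\tag{3.1}$$
In the second case $G_j(D^2w_j)=-1/\varepsilon_j$. So $G_j(D^2w_j)\le0$ a.e.

*Compactness.* Let $\widetilde{\mathcal P}^\pm$ be the Pucci operators with constants $\lambda$ and $\Lambda+1/\mu$. We have $1=F_j(A_j)\ge\lambda\operatorname{tr}A_j^+-\Lambda\operatorname{tr}A_j^-$ and $\operatorname{tr}A_j^-\ge\mu$. Therefore
$$\widetilde{\mathcal P}^+(-A_j)=(\Lambda+1/\mu)\operatorname{tr}A_j^--\lambda\operatorname{tr}A_j^+\ge0.$$
Thus, in both cases of (3.1),
$$\widetilde{\mathcal P}^-(D^2w_j)\le0\le\widetilde{\mathcal P}^+(D^2w_j).$$
By the Hölder estimate, a subsequence of $w_j$ converges locally uniformly to some $w$ with $|w|\le1$. We may also assume that $G_j\to G$ locally uniformly, with $G$ admissible.

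*The limit equation.* By stability, $G(D^2w)\le0$ in the viscosity sense. For the opposite inequality, let $\phi$ be a quadratic polynomial such that $w-\phi$ has a strict local maximum. Then $w_j-\phi$ has a local maximum for large $j$. By (T4),
$$D^2w_j\le D^2\phi+I/j$$
on a set of positive measure. The matrix $-A_j/\varepsilon_j$ has an eigenvalue at least $\mu/\varepsilon_j\to\infty$. So for large $j$ the second case of (3.1) cannot occur on this set. Hence $G_j(D^2\phi+I/j)\ge0$, and in the limit $G(D^2\phi)\ge0$. We conclude that $G(D^2w)=0$.

*Conclusion.* Let $q$ be the second order Taylor polynomial of $w$ at $0$. By (T3),
$$G(D^2q)=0,\qquad |D^2q|\le C,\qquad |w-q|\le C\rho^{2+\alpha}\ \text{ in }B_\rho,$$
with $C=C(n,\lambda,\Lambda)$. Fix $C_0=C+1$, and fix $\rho$ with $C\rho^\alpha\le\frac14$. By ellipticity there are $t_j\to0$ with $G_j(D^2q+t_jI)=0$. For large $j$, the polynomial $p'=p_j+\varepsilon_j(q+\frac12t_j|x|^2)$ has the required properties. This is a contradiction. ∎

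*Proof of Theorem 1.* Take $\varepsilon=\frac14\min\{\varepsilon_1(\mu/2),\,\mu/(4C_0)\}$. Fix $x\in B_{1/2}$ and put $r_k=\rho^k/2$. Starting from $p_0=p$, rescaled applications of Lemma 6 give polynomials $p_k$ with
$$F(D^2p_k)=1,\qquad |u-p_k|\le4\varepsilon2^{-k}r_k^2\ \text{ in }B_{r_k}(x),\qquad |D^2p_{k+1}-D^2p_k|\le4C_0\varepsilon2^{-k}.$$
The Hessians move by at most $8C_0\varepsilon\le\mu/2$ in total. So $\lambda_{\min}(D^2p_k)\le-\mu/2$ at every step, and the iteration never stops.

At almost every $x$, the function $u$ has a second order Taylor expansion. At such a point $D^2p_k\to D^2u(x)$, so $F(D^2u(x))=1$. ∎

## 4. Proof of Theorem 2

Applying (T1) to $R^{-2}u(Rx)$ for $R\ge1$ shows that $|D^2u|\le M$ in $\mathbb R^n$ for some $M$. If $|Z|=0$, then (T3) gives the first assertion.

Let $|Z|>0$, so that $K\ne\emptyset$, and suppose that $u$ is not convex. Since $D^2u=0$ a.e. on $Z$,
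$$-m:=\inf_{\Omega}\lambda_{\min}(D^2u)<0,\qquad\text{and}\qquad D^2u\ge-mI\ \text{ a.e.}$$

**Step 1: the extremal sequence.** Choose $x_j\in\Omega$ with $\lambda_{\min}(D^2u(x_j))\to-m$. Put
$$d_j=\operatorname{dist}(x_j,K)\in(0,\infty),\qquad v_j(y)=d_j^{-2}\big(u(x_j+d_jy)-u(x_j)\big).$$
It is essential that we measure the distance to $K$ rather than to $\Gamma$.

Each $v_j$ is a solution, $F(D^2v_j)=1$ in $B_1$, and
$$K(v_j)\cap\partial B_1\ne\emptyset.\tag{4.1}$$
In particular $|\nabla v_j(0)|\le M$. A subsequence converges in $C^1_{\rm loc}(\mathbb R^n)$, and by (T3) in $C^2_{\rm loc}(B_1)$, to a solution $v$. It satisfies $D^2v\ge-mI$ a.e. and $F(D^2v)=1$ in $B_1$. Moreover, $\partial_{ee}v(0)=-m$ for some unit vector $e$.

**Step 2: the limit is a saddle.** Let $D$ be the component of $\mathbb R^n\setminus K(v)$ containing $B_1$. By Lemma 5(i) and the strong maximum principle, $\partial_{ee}v\equiv-m$ in $D$. Since $D^2v+mI\ge0$, it follows that $(D^2v)e=-me$ in $D$. So, for some constant $c$,
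$$\partial_ev=-m(x\cdot e-c)\quad\text{in }D.$$
We have $\nabla v=0$ on $\partial D$, so $\partial D$ lies in the hyperplane $\Pi=\{x\cdot e=c\}$. Consequently $D$ contains each component of $\mathbb R^n\setminus\Pi$ that it meets.

Suppose $D\cap\Pi=\emptyset$. Then $D$ is a half-space and $v$ is constant on $\partial D=\Pi$. Integrating in the direction $e$ gives $D^2v=-m\,e\otimes e$ in $D$, which contradicts $F(D^2v)=1$.

Hence $D$ meets $\Pi$, and so it contains both open half-spaces. Thus $|Z(v)|=0$. By (T3), $v$ is a quadratic polynomial, with $F(D^2v)=1$ and $\lambda_{\min}(D^2v)=-m$.

**Step 3: contradiction.** We have $v_j\to v$ uniformly in $B_4$. Theorem 1, rescaled to $B_4$, gives $K(v_j)\cap B_2=\emptyset$ for large $j$. This contradicts (4.1).

Therefore $u$ is convex, and $Z$ is its set of minimum points. This convex set has positive measure, so it has nonempty interior. ∎

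## 5. Proof of Theorem 3

Rotating coordinates replaces $F$ by another admissible operator with the same constants. We do this without further comment.

**Lemma 7.** Let $v$ be a solution in $\mathbb R^n$ with bounded Hessian, $0\in\Gamma(v)$ and $v(0)=0$. Then either $v\in\mathcal Q$, or $v$ is convex and every blow-up of $v$ at $0$ is a half-space solution.

*Proof.* Suppose $v\notin\mathcal Q$. By Theorem 2, $v$ is convex and $Z=Z(v)$ is convex with nonempty interior. We may assume $Z\subset\{x_n\le0\}$. Let $v_0=\lim v_{r_j}$ be a blow-up.

Fix a vector $e$ with $-e\in\operatorname{int}Z$, and put $f=\partial_ev$. For small $|x|$, convexity gives $f(x)\ge f(x-e)=0$. Also $f$ is Lipschitz, $f(0)=0$, and $\mathcal P^-(D^2f)\le0$ in $\{x_n>0\}$. Hence
$$\beta(r)=\inf_{B_r^+}\frac f{x_n}$$
increases to a finite limit $\beta\ge0$ as $r\downarrow0$. It follows that $\partial_ev_0\ge\beta x_n$ in $\{x_n>0\}$.

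Suppose this inequality is strict at some point $y$, and let $R=2|y|$. The functions $\partial_ev_{r_j}-\beta(Rr_j)x_n$ are nonnegative supersolutions in $B_R^+$. For large $j$ they exceed a fixed positive constant on a fixed ball around $y$. By (T2),
$$\beta(Rr_j/2)\ge\beta(Rr_j)+c'$$
with $c'>0$ independent of $j$. This is impossible, because $\beta(r)$ converges. So $\partial_ev_0=\beta x_n$ in $\{x_n>0\}$.

The vectors $e$ considered span $\mathbb R^n$, so $\nabla v_0=x_nb$ in $\{x_n>0\}$ for some vector $b$. The Hessian is symmetric, so $b$ is parallel to $e_n$. Since $F(D^2v_0)=1$ there, $v_0=h_{e_n}$ in $\{x_n\ge0\}$.

Finally, the convex set $Z(v_0)$ contains the hyperplane $\{x_n=0\}$. It also contains the ray $\{-te:t>0\}$, which points strictly downward. Hence it contains $\{x_n\le0\}$, and $v_0=h_{e_n}$. ∎

Let $\mathcal C_s=\{y:y_n>s|y|\}$ and $s_0=\lambda/(20n\Lambda)$. Part (a) of the next lemma is the usual directional monotonicity argument; compare [PSU, Chapter 4] and [FS, §4].

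**Lemma 8.** For each $s\in(0,s_0]$ there is $\varepsilon_2(s)=\varepsilon_2(n,\lambda,\Lambda,s)>0$ with the following property. If $u$ is a solution in $B_1$ with $0\in\Gamma$ and $\|u-h_{e_n}\|_*<\varepsilon_2(s)$, then:

(a) $\partial_eu\ge0$ in $B_{1/2}$ for all $e\in\mathcal C_s$;

(b) in $B_{1/4}$, $\Gamma$ is a graph in the direction $e_n$ with Lipschitz constant at most $2s$, with $Z$ below it and $\Omega$ above it;

(c) $u\ge u(0)$ in $B_{1/4}$, with equality exactly on $Z\cap B_{1/4}$.

*Proof.* (a) For a unit vector $e\in\mathcal C_s$, let $w=(\lambda s)^{-1}\partial_eu-|\nabla u|^2$. The same expression for $h_{e_n}$ is nonnegative in $B_1$. So $w\ge-C\varepsilon_2/s$ in $B_1$.

Suppose $w(y)<0$ for some $y\in B_{1/2}$, and put $c_1=c_0/(4n\Lambda)$. If $\varepsilon_2$ is small, then $w+c_1|\cdot-y|^2$ is positive on $\partial B_{1/4}(y)$. It is nonnegative on $Z$. So it has a negative local minimum at a point of $\Omega$. There Lemma 5(i) gives $-c_0/2=\mathcal P^-(-2c_1I)\le-c_0$, a contradiction.

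To prove (b) and (c), we first show that
$$z\in Z\cap B_{1/2}\quad\Longrightarrow\quad u\equiv u(z)\ \text{ in }V_z:=(z-\mathcal C_s)\cap B_{1/2}.\tag{5.1}$$
By (a), $g=u(z)-u$ is nonnegative in the open convex set $V_z$. Also $\mathcal P^-(D^2g)\le-F(D^2u)\le0$. If (5.1) fails, then $g>0$ in $V_z$ by the strong maximum principle.

Let $\zeta(y)=y_n-2s|y|$. In $\mathcal C_{2s}$ we have $0<\zeta\le|y|$, $|\nabla\zeta|\ge1-2s$ and $D^2\zeta\ge-2s|y|^{-1}I$. Therefore
$$\mathcal P^-(D^2\zeta^{3/2})\ge\tfrac34\zeta^{-1/2}\big(\lambda(1-2s)^2-4n\Lambda s\big)>0.$$
Choose $r>0$ small, and then $c>0$ so small that $g(z-y)\ge c\,\zeta(y)^{3/2}$ on $\partial(\mathcal C_{2s}\cap B_r)$. By comparison, the same inequality holds inside. So $g(z-te_n)\ge c't^{3/2}$ for small $t>0$. This contradicts $u\in C^{1,1}_{\rm loc}$ and $\nabla u(z)=0$, and (5.1) follows.

(b) Let $z\in\Gamma\cap B_{1/2}$. By (5.1), $V_z\subset\operatorname{int}Z$. Also $(z+\mathcal C_s)\cap B_{1/2}\subset\Omega$, since otherwise (5.1) would put $z$ in $\operatorname{int}Z$. Taking $z=0$ shows that each segment $\{x'\}\times(-\frac14,\frac14)$ with $|x'|<\frac14$ meets $\Gamma$. The two cone inclusions show that it does so exactly once, and they give the Lipschitz bound.

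(c) Let $b=-\frac25e_n$. Then $x-b\in\mathcal C_s$ for all $x\in B_{1/4}$. By (a), $u(x)\ge u(b)$. By (5.1), equality holds if $x\in Z$, and in particular $u(b)=u(0)$. Conversely, a point of equality is a local minimum, so it lies in $Z$. ∎

*Proof of Theorem 3.* Call a function *$\varepsilon$-flat* if its $\|\cdot\|_*$-distance from some half-space solution is less than $\varepsilon$. Put $\varepsilon_*=\varepsilon_2(s_0)$.

**Case 1: $u_t$ is $\varepsilon_*$-flat for some $t\in(0,1]$.** We prove (R) with $r_0=t/4$. Lemma 8 gives a Lipschitz graph and the assertion about $u-u(0)$.

Let $z\in\Gamma\cap B_{r_0}$, and let $v$ be any blow-up at $z$. Then $v$ vanishes on an open cone, so $v\notin\mathcal Q$. By Lemma 7, $v$ is convex, and for every $s\le s_0$ some rescaling of $v$ is $\varepsilon_2(s)$-flat. Hence so is some $u_{z,r}$. By Lemma 8, in a neighborhood of $z$ the set $\Gamma$ is a $2s$-Lipschitz graph in some direction $e^s$.

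Thus, for every $z$ and $s$, the a.e. defined unit normal has oscillation $O(s)$ near $z$. So $\Gamma\cap B_{r_0}$ is $C^1$. As $s\to0$, the directions $e^s$ converge to the normal $\nu$ at $z$ that points into $\Omega$.

By Lemma 8(a), $\partial_ev\ge0$ whenever $e\cdot\nu>0$. So $v$ depends only on $y\cdot\nu$, and it vanishes where $y\cdot\nu\le0$. Since $v$ is convex and $0\in\Gamma(v)$, we get $Z(v)=\{y\cdot\nu\le0\}$. Hence $v=h_\nu$. This proves (R), and shows that the points of type (R) form a relatively open subset of $\Gamma$.

**Case 2: no $u_t$ with $t\le1$ is $\varepsilon_*$-flat.** Define
$$\sigma(r)=r+\sup\operatorname{dist}_*(u_t,\mathcal Q).$$
The supremum is over all $t\le r$ and all solutions in $B_1$ with $|D^2u|\le M$ and $0\in\Gamma$ that fall under Case 2.

Suppose $\sigma(0+)>0$. By Lemma 5(ii), there are such solutions $u^j$ and scales $t_j\to0$ for which $u^j_{t_j}$ converges to a global solution $v\notin\mathcal Q$ with $0\in\Gamma(v)$. By Lemma 7, $v_\tau$ is $\varepsilon_*$-flat for some $\tau$. Then $u^j_{\tau t_j}$ is $\varepsilon_*$-flat for large $j$, a contradiction.

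So $\sigma(0+)=0$, and the first part of (S) holds. The second part follows from Theorem 1. The alternatives (R) and (S) exclude each other, because a half-space solution has positive distance from $\mathcal Q$.

**The width criterion.** If $F(A)=1$, then $A$ has an eigenvalue at least $1/(n\Lambda)$. If also $\|u_r-p_A\|_*\le d$, then $Z(u_r)\cap B_1\subset\{|Ay|\le d\}$, a set of width at most $2n\Lambda d$. So the width hypothesis implies
$$\operatorname{dist}_*(u_r,\mathcal Q)\ge2\sigma(r),$$
which excludes (S).

For fixed $r\le\frac12$, the solutions with $u(0)=0$, $0\in\Gamma$ and $|D^2u|\le M$ that satisfy this inequality form a compact set in $C^1_{\rm loc}(B_1)$. Each of them is $\varepsilon_*$-flat at some scale $t<1$, and flatness at a given scale is an open condition. So finitely many scales suffice, which gives a uniform $r_0$. ∎

## 6. Proof of Theorem 4

By Theorem 3, at a singular point $u$ is close to $\mathcal Q$ at all small scales. We must show that the approximating polynomial cannot drift.

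**Proposition 9.** Let $F\in C^1$, and let $\bar A\ge0$ satisfy $F(\bar A)=1$ and $DF(\bar A)=I$. For every sufficiently small $\eta>0$ there is $\delta>0$ with the following property. If $u$ is a solution in $B_1$ with $0\in\Gamma$, and
$$\|u-p_{\bar A}\|_*\le\delta,\qquad \operatorname{dist}_*(u_r,\mathcal Q)\le\delta\quad\text{for all }r\in(0,1],$$
then $|\nabla u(x)-\bar Ax|\le2\eta|x|$ in $B_1$.

*Proof.* In Step 2 we choose $\rho\in(0,\frac14]$ and an integer $J\ge1$, depending only on $n,\lambda,\Lambda$. Next we choose $\eta$, and finally $\delta$.

Constants $C$ depend only on $n,\lambda,\Lambda$, and not on $\rho$ or $J$. Constants $C'$ may also depend on $\rho$ and $J$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $\delta\to0$, with the other parameters fixed, uniformly in $u$ and in all indices.

**Step 0: setup.** Fix a smooth, radial, radially nonincreasing $\varphi\ge0$ with $\int\varphi=1$, which is constant on $B_{1/2}$ and vanishes outside $B_{3/4}$. For $k\ge0$ put
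$$u^k=u_{\rho^k},\qquad H_k=\int\varphi\,D^2u^k,\qquad a_k=\min_p\|u^k-p\|_{L^1(B_1)}.$$
The minimum is over all quadratic polynomials $p$, not necessarily homogeneous, with $F(D^2p)=1$. Let $A_k$ be the unique matrix of the form $H_k+tI$ with $F(A_k)=1$.

For any competitor $p$, integration by parts and ellipticity give
$$|H_k-D^2p|+|A_k-D^2p|\le C\|u^k-p\|_{L^1(B_1)}.\tag{6.1}$$
Take a minimizing $p$, replace its quadratic part by $p_{A_k}$, and subtract the result from $u^k$. This gives a function $v_k$ with
$$D^2v_k=D^2u^k-A_k,\qquad \|v_k\|_{L^1(B_1)}+|H_k-A_k|\le Ca_k.\tag{6.2}$$
The rescaled minimizer $\rho^{-2}p(\rho\,\cdot)$ is a competitor at level $k+1$. So (6.1) gives
$$a_{k+1}+|A_{k+1}-A_k|\le C\rho^{-n-2}a_k.\tag{6.3}$$
The hypotheses and (6.1) also give, for all $k$,
$$a_k+\|u^k-p_{A_k}\|_*+|A_0-\bar A|\le C\delta.\tag{6.4}$$

It suffices to prove that $|A_k-\bar A|\le\eta$ for all $k$. Indeed, for $\rho^{k+1}\le|x|<\rho^k$, (6.4) then gives $|\nabla u(x)-\bar Ax|\le(\eta+C\delta/\rho)|x|$.

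Suppose instead that $N\ge1$ is the first index with $|A_N-\bar A|>\eta$. From now on $k<N$. Put
$$\theta=\max_{|A-\bar A|\le\eta}|DF(A)-I|,$$
which tends to $0$ with $\eta$. Since $F(A_k)=F(\bar A)$,
$$|\operatorname{tr}(A_k-\bar A)|\le\theta\eta.\tag{6.5}$$

Let $L_k=DF(A_k):D^2$ and $f_k=-L_kv_k$. By the equation and the convexity of $F$,
$$f_k=\chi_{Z(u^k)}+\big[F(A_k+D^2v_k)-F(A_k)-DF(A_k):D^2v_k\big]\ge0\quad\text{a.e.}\tag{6.6}$$
Testing against $\varphi$ and using (6.2), we obtain $\int_{B_{1/2}}f_k\le Ca_k$.

**Step 1: a formula for the drift.** Put $s=\rho^J$, $\varphi_s=s^{-n}\varphi(\cdot/s)$ and $\psi=\varphi_s-\varphi$. The function $\psi$ is radial with integral zero. So $\psi=\Delta\Psi$ for a smooth radial $\Psi$ that vanishes outside $B_{3/4}$.

Write $t=|y|$ and $\hat y=y/|y|$. Since $\Psi'(t)=\frac{t}{n|B_t|}\int_{B_t}\psi$, we find
$$(D^2\Psi)^\circ=-\kappa\,\Big(\hat y\otimes\hat y-\frac In\Big),$$
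where
$$\kappa(t)=\frac1{|B_t|}\int_{B_t}\psi-\psi(t)=t^{-n}\int_t^{t/s}\big(-\varphi'(\tau)\big)\tau^n\,d\tau.$$
Thus $0\le\kappa\le C'$, and $\kappa$ is supported in $\{s/2\le|y|\le3/4\}$.

For $t\le\frac12$ we have $\kappa+\varphi_s=|B_t|^{-1}\int_{B_t}\varphi_s$. If $t\le s$, this is at least $1/|B_s|$. If $s\le t\le\frac12$, then $\varphi_s(t)=0$ and $\kappa=1/|B_t|$. In both cases,
$$\kappa+s^n\varphi_s\ge1/|B_1|\quad\text{in }B_{1/2}.\tag{6.7}$$

Integration by parts gives
$$H_{k+J}-H_k=\int\psi\,D^2v_k=\int\Delta v_k\,D^2\Psi.$$
Take trace-free parts, write $\Delta v_k=-f_k+(\Delta-L_k)v_k$, and integrate the last term by parts. This yields
$$(A_{k+J}-A_k)^\circ=\int\kappa f_k\Big(\hat y\otimes\hat y-\frac In\Big)dy+R_k,\qquad |R_k|\le C'\theta a_k.\tag{6.8}$$
Set $m_k=\int\kappa f_k\ge0$.

**Step 2: the masses $m_k$ control the errors $a_k$.** We claim that
$$\sum_{k<N}a_k\le C'\sum_{k<N}m_k+o(1).\tag{6.9}$$

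Let $w$ be the convolution of $-f_k\chi_{B_{1/2}}$ with the fundamental solution of the constant coefficient operator $L_k$. Then
$$\|w\|_{L^1(B_1)}\le C\int_{B_{1/2}}f_k\le Ca_k,$$
and $h=v_k-w$ solves $L_kh=0$ in $B_{1/2}$. The second order Taylor polynomial $q$ of $h$ at $0$ satisfies
$$L_kq=0,\qquad |D^2q|\le Ca_k,\qquad |h-q|\le C\rho^3a_k\ \text{ in }B_\rho.$$
Since $F\in C^1$, we have $F(A_k+D^2q)=1+o(1)a_k$. So the polynomial $(u^k-v_k)+q$, corrected by a term $o(1)a_k|y|^2$ and rescaled, is a competitor for $a_{k+1}$. Hence
$$a_{k+1}\le(C\rho+o(1))a_k+C\rho^{-n-2}\int_{B_{1/2}}f_k.$$
By (6.2) and (6.3),
$$\int\varphi_sf_k=-DF(A_k):(H_{k+J}-A_k)\le C\rho^{-n-2}\sum_{i=0}^{J-1}a_{k+i}.$$
Combining the last two inequalities with (6.7), we get
$$a_{k+1}\le(C\rho+o(1))a_k+C\rho^{nJ-2n-4}\sum_{i=0}^{J-1}a_{k+i}+C'm_k.$$

Fix $\rho$ with $C\rho\le\frac18$, and then $J$ with $CJ\rho^{nJ-2n-4}\le\frac14$. Sum over $k<N$. By (6.4), the end terms $a_0$ and $a_N,\dots,a_{N+J}$ are $o(1)$. We obtain
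$$\sum_{k<N}a_k\le\frac12\sum_{k<N}a_k+C'\sum_{k<N}m_k+o(1),$$
which proves (6.9).

**Step 3: $f_k$ is negligible in directions where $A_k$ is not small.** Let
$$E_k=\{y\in\operatorname{supp}\kappa:\ |A_k\hat y|>\eta/(16n)\}.$$
For $y\in E_k$ we have $|A_ky|\ge s\eta/(32n)$. Since $|A_k|\le|\bar A|+\eta$, there is $d\in(0,\frac14)$, independent of $\delta,k,y$, such that $|A_kz|\ge s\eta/(64n)$ for all $z\in B_d(y)$.

By (6.4), if $\delta$ is small then $\nabla u^k\ne0$ in $B_d(y)$. In this ball $G(D^2v_k)=0$, where $G=F(A_k+\cdot)-1$ is admissible. So (T3) gives $|D^2v_k(y)|\le Cd^{-n-2}a_k$. By (6.6) and the continuity of $DF$,
$$f_k\le o(1)\,a_k\quad\text{on }E_k.\tag{6.10}$$

**Step 4: comparison with a positive definite matrix.** Assume $\eta\le|\bar A|$, and put
$$A_*=(1-\omega)\bar A+\omega\,\frac{\operatorname{tr}\bar A}nI,\qquad \omega=\frac\eta{4|\bar A|}.$$
Since $\bar A\ge0$, we have $\operatorname{tr}\bar A\ge|\bar A|$. Therefore
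$$A_*\ge\frac\eta{4n}I,\qquad \operatorname{tr}A_*=\operatorname{tr}\bar A,\qquad |A_*-\bar A|\le\frac\eta4.$$

For every index $i$ let $Y_i=(A_i-A_*)^\circ$. For $k<N$ we have $|Y_k|\le2\eta$. Take $\eta$ so small that $\theta\le\frac1{16}$. For $y\in\operatorname{supp}\kappa\setminus E_k$, (6.5) gives
$$Y_k:\Big(\hat y\otimes\hat y-\frac In\Big)=A_k\hat y\cdot\hat y-A_*\hat y\cdot\hat y-\frac{\operatorname{tr}(A_k-\bar A)}n\le-\frac\eta{8n}.$$
By (6.3) and (6.4), $|Y_{k+J}-Y_k|^2\le C'a_k^2=o(1)a_k$. Using (6.8) and (6.10), we conclude that
$$|Y_{k+J}|^2-|Y_k|^2\le-\frac\eta{4n}m_k+\big(C'\theta\eta+o(1)\big)a_k.$$
Sum over $k<N$ and use (6.9):
$$\sum_{i=0}^{J-1}\big(|Y_{N+i}|^2-|Y_i|^2\big)\le\Big(-\frac\eta{4n}+C'\theta\eta+o(1)\Big)\sum_{k<N}m_k+o(1).$$

The constant $C'$ does not depend on $\eta$. Take $\eta$ so small that $C'\theta\le1/(8n)$. For small $\delta$ the coefficient of $\sum m_k$ is then negative, so the right side is at most $o(1)$.

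Consecutive matrices $A_i$ differ by $o(1)$, so the left side equals $J(|Y_N|^2-|Y_0|^2)+o(1)$. Hence
$$|Y_N|\le|Y_0|+o(1)\le\frac\eta4+o(1),$$
and so $|(A_N-\bar A)^\circ|\le\frac\eta2+o(1)$. By (6.5) with $k=N-1$, we also have $|\operatorname{tr}(A_N-\bar A)|\le\frac\eta{16}+o(1)$. Thus $|A_N-\bar A|<\eta$ for small $\delta$. This contradicts the choice of $N$. ∎

*Proof of Theorem 4.* Fix $x_0\in\Sigma$, and let $p_{\bar A}\in\mathcal Q$ be a blow-up at $x_0$. We claim that for every $\eta>0$ there is a neighborhood $V$ of $x_0$ such that
$$|\nabla u(y)-\bar A(y-x)|\le2\eta|y-x|\qquad\text{for all }x\in\Sigma\cap V,\ y\in V.\tag{6.11}$$

If $x_0\notin K$, then $u$ is $C^2$ near $x_0$, and the claim is immediate.

If $x_0\in K$, then $\bar A\ge0$ by Theorem 3. Let $T=DF(\bar A)^{1/2}$. Replace $u$ by $u(T\,\cdot)$, $F$ by $X\mapsto F(T^{-1}XT^{-1})$, and $\bar A$ by $T\bar AT$. The new operator is admissible, with new ellipticity constants. The equation, the type of each blow-up, and the claim are invariant under this change. So we may assume $DF(\bar A)=I$.

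Let $\eta$ be small, and take $\delta$ from Proposition 9. By Theorem 3, there is $r_1>0$ such that $\operatorname{dist}_*(u_{x,r},\mathcal Q)\le\delta$ for all $r\le r_1$ and all $x\in\Sigma$ near $x_0$. Choose $r_2\le r_1$ with $\|u_{x_0,r_2}-p_{\bar A}\|_*<\delta$. By continuity, the same inequality holds for $u_{x,r_2}$ when $x\in\Sigma$ is near $x_0$. Proposition 9, applied to $u_{x,r_2}$, gives (6.11).

Taking $x=x_0$ in (6.11) shows that $\nabla u$ is differentiable at $x_0$, with derivative $A(x_0):=\bar A$. So the blow-up is unique. This holds at every point of $\Sigma$.

Letting $y\to x$ in (6.11) shows that $A(x)-A(x_0)$ has operator norm at most $2\eta$ for $x\in\Sigma\cap V$. So $A$ is continuous. Taking $y\in\Sigma\cap V$, where $\nabla u(y)=0$, gives
$$|A(x)(y-x)|\le4\eta|y-x|\qquad\text{for all }x,y\in\Sigma\cap V.$$

The set $\Sigma$ is relatively closed in $U$, so $S=\Sigma\cap\overline{B_r(x_0)}$ is compact for small $r$. By the last inequality and compactness, $|A(x)(y-x)|=o(|y-x|)$ uniformly for $x,y\in S$. Whitney's extension theorem now gives $W\in C^1(\mathbb R^n;\mathbb R^n)$ with $W=0$ and $DW=A$ on $S$.

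Let $\pi$ be the orthogonal projection onto the range of $A(x_0)$. As a map into that range, $\pi\circ W$ is a submersion at $x_0$. Near $x_0$, its zero set is therefore a $C^1$ manifold of dimension $\dim\ker A(x_0)$, and it contains $\Sigma$. This dimension is at most $n-1$, because $F(A(x_0))=1$ implies $A(x_0)\ne0$. ∎
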